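\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
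\newcommand{\dg}[1]{\langle #1\rangle}

\title{Non-existence of pencils on orthogonal Shimura varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Gamma$ be a lattice acting on the Hermitian symmetric domain of $\SO(n,2)$.
We prove that if $n$ exceeds an absolute constant, then the quotient admits no non-constant holomorphic map to a curve.
Equivalently, every non-constant automorphic function for $\Gamma$ has points of indeterminacy.
On compact Shimura varieties of large even dimension we obtain a B\'ezout inequality for nef classes, uniform in the field and in the level.
The proof combines a formula for the cubic intersection form with a large sieve inequality for special divisors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An automorphic function of one variable is a holomorphic map to $\PP^1$.
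In several variables such a function is undefined where its zeros meet its poles.
One may ask whether this can be avoided, that is, whether a locally symmetric variety can fiber over a curve.
In rank one it can, in every dimension.
For instance, Picard modular varieties of deep level map onto elliptic curves, by the description of their Albanese varieties in \cite[Theorem~1.1]{Liu}.

For an irreducible domain of higher rank, the first Betti number vanishes by Kazhdan's theorem~\cite{Kaz}, so the base has genus zero.
The rigidity theorems of Mok~\cite{Mok} and Koziarz--Mok~\cite{KoM} concern targets of non-positive curvature or maps without critical points, and do not apply to pencils over $\PP^1$.
For compact quotients of the classical higher rank domains not of type~IV, the Vogan--Zuckerman classification~\cite{VZ} gives $h^{1,1}=1$, which excludes every fibration.

The domains of type IV, associated to $\SO(n,2)$, behave differently.
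Their quotients contain the \emph{special divisors} of Kudla and Millson~\cite{KM}, two of which may well be disjoint, and their Picard numbers are unbounded; see~\cite{BLMM}.
Results on the Picard groups of Baily--Borel compactifications, such as those of Li and Ye~\cite{LY}, constrain only maps that extend to the boundary, and say nothing about compact quotients.
As far as we know, the existence of pencils has remained open in type~IV.
In this paper we decide it for all lattices, outside a bounded range of dimensions.

\begin{thm}\label{thm:main}
There is an absolute constant $n_0$ with the following property.
Let $\cD$ be the Hermitian symmetric domain of $\SO(n,2)$, with $n\ge n_0$, and let $\Gamma\subset\mathrm{Aut}(\cD)$ be any lattice.
Then every holomorphic map from $\Gamma\backslash\cD$ to a Riemann surface is constant.
\end{thm}

We have not computed $n_0$, and we make no claim on bases of higher dimension.
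We use the theorem of Bergeron, Millson and Moeglin~\cite{BMM} recalled as Theorem~\ref{thm:BMM} below.
It rests on Arthur's endoscopic classification~\cite{Art}, and our results share this dependence.

\subsection{Overview of the proof}
By restriction to subvarieties, it suffices to consider a compact connected Shimura variety $X$ of even dimension $n$, attached to a quadratic space over a totally real field $F\ne\QQ$; see Section~\ref{sec:setup}.
Let $\kappa$ be the class of the ample line bundle of modular forms of weight one.
For $\eta\in H^{2j}(X,\CC)$ we put
\[
\dg{\eta}=\int_X\eta\,\kappa^{n-j}\Big/\int_X\kappa^n .
\]
The fiber class of a pencil is nef and non-zero, and its square vanishes.
The following inequality rules this out.

\begin{thm}\label{thm:nef}
There are absolute constants $n_1,\delta>0$ such that, if $X$ is as above and $n\ge n_1$, then all nef classes $L_1,L_2\in H^{1,1}(X,\RR)$ satisfy
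\[
\dg{L_1L_2}\ge\big(\tfrac12-e^{-\delta n}\big)\dg{L_1}\dg{L_2}.
\]
\end{thm}

The proof has two ingredients.
A class $\alpha\in H^{1,1}(X)$ is \emph{primitive} if $\dg\alpha=0$, and $\alpha^0=\alpha-\dg\alpha\kappa$ is the primitive part of $\alpha$.
By the Hodge index theorem, $(\alpha,\alpha')_H=-\dg{\alpha\overline{\alpha'}}$ is a scalar product on primitive classes.
We denote its norm by $\|\cdot\|$.
Let $\cS$ be the set of irreducible special divisors of $X$, and let
\[
u_\alpha(Z)=\dg{\alpha Z}/\dg Z,\qquad Z\in\cS,
\]
be the normalized degree of $\alpha$ on $Z$.

\begin{thm}\label{thm:cubic}
Let $n\ge12$.
For all primitive classes $\alpha_1,\alpha_2,\alpha_3$ we have
\[
\dg{\alpha_1\alpha_2\alpha_3}=-\sum_{Z\in\cS}\dg Z\,u_{\alpha_1}(Z)\,u_{\alpha_2}(Z)\,u_{\alpha_3}(Z),
\]
and the series converges absolutely.
\end{thm}

Kudla~\cite{Ku97,Ku20} expressed triple intersections of special cycles through pullbacks of Siegel Eisenstein series.
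We obtain Theorem~\ref{thm:cubic} by unfolding such a pullback along the orbits found by Garrett~\cite{Gar} and Piatetski-Shapiro--Rallis~\cite{PSR}.

For a finitely supported function $c$ on $\cS$ we write
\[
Z(c)=\sum_Zc(Z)[Z]\qquad\text{and}\qquad\|c\|_p^p=\sum_Z\dg Z|c(Z)|^p.
\]

\begin{thm}\label{thm:sieve}
There are absolute constants $C,\delta>0$ such that, for $n\ge C$, every finitely supported $c\colon\cS\to\RR_{\ge0}$ satisfies
\begin{align}
\|Z(c)^0\|^2&\le(1+e^{-\delta n})\|c\|_2^2+e^{-\delta n}\|c\|_1^2,\label{eq:LS1}\\
\|Z(c)^0\|^2&\le(nR)^C\big(\|c\|_2^2+R^{-n/2}\|c\|_1^2\big)\qquad\text{for all }R\ge1.\label{eq:LS2}
\end{align}
\end{thm}

This is a large sieve inequality in the spirit of Deshouillers and Iwaniec~\cite{DI}, and it also comes from a Kuznetsov formula.
We control the Kloosterman terms by positivity, so that all quantitative estimates take place on $\SL_2(\RR)$.
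This is why the constants depend neither on $F$ nor on the level.

The two theorems conflict with the existence of a pencil.
If its fiber class is scaled to $\kappa+\alpha$ with $\alpha$ primitive, then $\|\alpha\|=1$, $\dg{\alpha^3}=2$ and $u_\alpha\ge-1$.
By Theorem~\ref{thm:cubic}, the divisors with $u_\alpha<0$ must contribute at least $2$ to $\dg{\alpha^3}$.
Theorem~\ref{thm:sieve} allows them to contribute at most $1+o(1)$.

\subsection{Some geometric consequences}
The exceptional domains have bounded dimension.
Hence Theorem~\ref{thm:main} and the equality $h^{1,1}=1$ mentioned above give the following.

\begin{cor}
The compact quotients of irreducible bounded symmetric domains of rank at least two that fiber over a curve have bounded dimension.
\end{cor}

If two disjoint non-zero effective divisors have proportional classes, then these classes are nef of square zero.
A linear relation among pairwise disjoint prime divisors would produce such a pair.

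\begin{cor}
Let $X$ be as in Theorem~\ref{thm:nef}.
Then any two non-zero effective divisors with proportional classes meet, and pairwise disjoint prime divisors have linearly independent classes.
\end{cor}

Finally, \eqref{eq:LS2} with $R=\dg Z^{2/n}$ gives $\|[Z]/\dg Z-\kappa\|\le n^C\dg Z^{-1/2+C/n}$ whenever $\dg Z\ge1$.
This is a uniform version of the equidistribution of special divisors in cohomology studied, for fixed varieties over $\QQ$, in~\cite{BM,Zuf}.

\section{The Kudla--Millson generating series}\label{sec:setup}

In this section we fix the notation and state the results on special divisors that we need.

\subsection{Orthogonal Shimura varieties}
Let $F\ne\QQ$ be a totally real field, with adeles $\Ad$ and finite adeles $\Ad_f$.
Let $(V,Q)$ be a quadratic space over $F$ of even dimension $2k=n+2\ge14$, with bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$.
We assume that $V$ has signature $(n,2)$ at a real place $v_0$ and is positive definite at the other real places.
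Let $\cD$ be a component of the space of oriented negative planes in $V_{v_0}$.
For a neat congruence subgroup $\Gamma\subset\SO(V)(F)$ preserving $\cD$, the quotient $X=\Gamma\backslash\cD$ is a projective manifold.

If $x\in V$ and $Q(x)$ is totally positive, written $Q(x)\gg0$, then the planes orthogonal to $x$ map onto a prime divisor $Z_x\subset X$.
These divisors form the set $\cS$.
The main theorem of~\cite{BMM} contains the following statement.

\begin{thm}[Bergeron--Millson--Moeglin]\label{thm:BMM}
The space $H^{1,1}(X)$ is spanned by $\kappa$ and the classes of special divisors.
\end{thm}

In a finite cover, the preimage of $Z\in\cS$ is a sum of special divisors, all with the same value of $u_\alpha$, whose normalized degrees add up to $\dg Z$.
Therefore it suffices to prove Theorems~\ref{thm:nef}--\ref{thm:sieve} after shrinking $\Gamma$.

\begin{lemma}\label{lem:spin}
Let $K\subset\Spin(V)(\Ad_f)$ be a compact open subgroup containing the kernel of the map to $\SO(V)(\Ad_f)$.
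Then the image $\Gamma_K$ of $\Spin(V)(F)\cap K$ in $\SO(V)(F)$ is a congruence subgroup.
\end{lemma}
\begin{proof}
The map of adelic groups is proper, so some compact open $K'\subset\SO(V)(\Ad_f)$ has its preimage inside $K$.
The spinor norm takes finitely many values on the finitely generated group $\SO(V)(F)\cap K'$, and each non-trivial value is a non-square at some finite place.
After shrinking $K'$, it is trivial on this group, which then lies in $\Gamma_K$.
\end{proof}

Every congruence subgroup contains some $\Gamma_K$, so we assume until the end of Section~\ref{sec:nef} that $\Gamma=\Gamma_K$.

\subsection{The Weil representation}
Put $e(s)=e^{2\pi is}$, and let $\psi$ be the character of $F\backslash\Ad$ that equals $e$ at every real place.
Measures on vector spaces are self-dual.
Let $\VV$ be the quadratic space over $\Ad$ that agrees with $V$ away from $v_0$ and is \emph{positive definite} of dimension $2k$ at $v_0$.
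We denote by $\omega$ the Weil representation of $\Sp_{2r}(\Ad)$ on the Schwartz space $S(\VV^r)$.

In $G=\SL_2$ let $n(a)=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, $m(a)=\left(\begin{smallmatrix}a&0\\0&1/a\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
Let $N$ and $T$ be the groups formed by the $n(a)$ and the $m(a)$.
At each place,
\begin{gather*}
\omega(n(a))\Phi(x)=\psi(aQ(x))\Phi(x),\qquad\omega(m(a))\Phi(x)=\chi(a)|a|^k\Phi(ax),\\
\omega(w)\Phi(x)=\epsilon_v\int\Phi(y)\psi((x,y))\,dy,
\end{gather*}
where $\chi$ is the discriminant character of $V$.
At the real places $\chi=\mathrm{sgn}^k$ and $\epsilon_v=i^k$.
The Weil index of $V_{v_0}$ is $i^{k-2}$, hence $\prod_v\epsilon_v=-1$.
If $\|g_v\|$ is the largest absolute value of an entry of $g_v$, the Cartan decomposition gives
\begin{equation}\label{eq:decay}
(\omega(g)\Phi,\Phi')_{L^2}=O\Big(\prod\nolimits_v\|g_v\|^{-k}\Big).
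\end{equation}
The function $\prod_v\|g_v\|^{-4}$ is integrable on $G(\Ad)$, and so it is summable over $G(F)$, locally uniformly under translations.
Up to Section~\ref{sec:kuz} included, implied constants may depend on all the data, since they serve only to justify convergence.

For $t\gg0$ let $\Omega_t=\{x\in\VV:Q(x)=t\}$, with the measure $\mu_t=dx/dQ$.
By Weil~\cite{Wei}, the fiber integrals of a Schwartz function along $Q$ are continuous, they may be recovered by Fourier inversion, and Poisson summation applies to them:
\begin{equation}\label{eq:poisson}
\sum_{b\in F}\int_\VV\Psi(x)\psi(bQ(x))\,dx=\sum_{t\gg0}\int_{\Omega_t}\Psi\,d\mu_t,\qquad\Psi\in S(\VV).
\end{equation}

\subsection{The geometric Siegel--Weil formula}
\begin{defi}
We call $\Phi\in S(\VV)$ \emph{Gaussian} if $\Phi(x)=\varphi(x_f)\,e(\Tr\tau Q(x_\infty))$, with $\varphi\in S(V(\Ad_f))^K$ and $\tau$ in the product of $[F:\QQ]$ upper half-planes.
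Its generating series is
\[
\theta(\Phi)=-\varphi(0)\kappa+\sum_{x\in\Gamma\backslash V,\ Q(x)\gg0}\varphi(x)\,e(\Tr\tau Q(x))\,[Z_x].
\]
\end{defi}
This series converges in $H^{1,1}(X)$ by~\cite{KM}.
We write $\theta^0(\Phi)$ for its primitive part, and $P_r$ for the Siegel parabolic subgroup of $\Sp_{2r}$.

\begin{thm}[Kudla]\label{thm:SW}
For $r\le3$ and Gaussian $\Phi_1,\dots,\Phi_r$ we have
\[
(-1)^r\dg{\theta(\Phi_1)\cdots\theta(\Phi_r)}=\sum_{\gamma\in P_r(F)\backslash\Sp_{2r}(F)}\omega(\gamma)(\Phi_1\otimes\dots\otimes\Phi_r)(0),
\]
and the series converges absolutely.
\end{thm}

This combines the product formula and the degree formula for special cycles; see \cite[Sections 6 and 10]{Ku97} and \cite[Section 1.1 and Proposition 2.2]{Ku20}.
The degree formula is stated there for the disconnected Shimura variety.
In our range every component has the same normalized degree, for the following reason.
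The stabilizer of a tuple $x$ spanning a totally positive subspace of dimension at most three is a spin group, non-compact at $v_0$.
By strong approximation and the equality of Tamagawa numbers, the normalized degree of the cycle of $x$ is an archimedean constant times the volume of the orbit $Kx$.
Thus the normalized degree of a weighted cycle is a sum of integrals of its weight function over the varieties $\Spin(V)(\Ad_f)x$.
Passing to another component translates the weight function by an element of $\SO(V)(\Ad_f)$, which does not change these integrals.

Let $\cT$ be a set of representatives of the totally positive square classes of $F$.
By strong approximation, the $\Gamma$-orbits of vectors of norm $t\in\cT$ in $V$ correspond to the $K$-orbits of such vectors in $V(\Ad_f)$.
Since $\Gamma$ is neat, each $Z\in\cS$ arises from exactly two orbits, exchanged by $-1$.
We therefore regard functions on $\cS$ as even $K$-invariant functions on $\bigsqcup_{t\in\cT}\Omega_t$ that do not depend on $x_\infty$.
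For $r=1$, Theorem~\ref{thm:SW} and~\eqref{eq:poisson} give $\dg{\theta(\Phi)}=-\varphi(0)+\sum_{t\gg0}\int_{\Omega_t}\Phi\,d\mu_t$.
Comparing Fourier coefficients, we get
\begin{equation}\label{eq:mass}
\sum_{Z\in\cS}\dg Z\,c(Z)=\frac12\sum_{t\in\cT}\int_{\Omega_t}c\,d\mu_t .
\end{equation}

\section{The unfolding of the cubic intersection form}

In this section we prove Theorem~\ref{thm:cubic}.
For Gaussian $\Phi$ and $x\in\bigcup_{t\gg0}\Omega_t$ we consider the Poincar\'e series and its majorant
\[
P_\Phi(x)=\sum_{\gamma\in N(F)\backslash G(F)}\omega(\gamma)\Phi(x),\qquad
\widetilde P_\Phi(x)=\sum_{\gamma\in N(F)\backslash G(F)}|\omega(\gamma)\Phi(x)|.
\]

\begin{lemma}\label{lem:conv}
The function $\widetilde P_\Phi$ is bounded, and $\sum_{t\in\cT}\int_{\Omega_t}\widetilde P_\Phi^{\,3}\,d\mu_t<\infty$.
\end{lemma}
\begin{proof}
Choose norms on the spaces $\VV_v$, given by a large lattice at the finite places and by a small multiple of $\sqrt Q$ at the real ones.
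Then the translates of $\Phi$ under a standard maximal compact subgroup of $G(\Ad)$ are all bounded by a multiple of
\[
\Phi^*(x)=\prod_{v\nmid\infty}\mathbf 1_{\|x_v\|\le1}\prod_{v\mid\infty}e^{-\|x_v\|^2}.
\]
The height $H(x)=\prod_v\|x_v\|$ is bounded below on $\bigcup\Omega_t$, by the product formula for $Q(x)$.
The compactness of the group of idele classes of norm one gives $\sum_{b\in F^\times}\Phi^*(bax)=O\big((|a|H(x))^{-A}\big)$ for every idele $a$ and every fixed $A>1$.
Let $m(a_\gamma)$ be the torus part of $\gamma$ in the Iwasawa decomposition.
For $1<A<k-2$ we obtain
\begin{equation}\label{eq:major}
\widetilde P_\Phi(x)=O\Big(H(x)^{-A}\sum_{\gamma\in TN(F)\backslash G(F)}|a_\gamma|^{k-A}\Big)=O\big(H(x)^{-A}\big).
\end{equation}

By Minkowski's theorem, $\sum_{b\in F^\times}\Phi^*(bax)$ is bounded below when $|a|H(x)$ is small.
Given a large $Y$, take for $a$ a real scalar at the infinite places, with $|a|$ a small multiple of $1/Y$.
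The measure of $\{H\le Y\}$ in $\bigsqcup_{t\in\cT}\Omega_t$ is then at most a constant times
\[
\sum_{t\gg0}\int_{\Omega_t}\Phi^*(ax)\,d\mu_t=|a|^{-2k}\sum_{b\in F}\int_\VV\Phi^*(x)\psi(ba^{-2}Q(x))\,dx=O(Y^{2k}),
\]
where we used~\eqref{eq:poisson} and bounded the $b$-th integral by $O(\prod_v\max(1,|b|_v)^{-k})$.
Since $k>6$, we may take $3A>2k$ in~\eqref{eq:major}, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:unfold}
For Gaussian $\Phi_1,\Phi_2,\Phi_3$ we have
\begin{align}
\dg{\theta^0(\Phi_1)\theta^0(\Phi_2)}&=-\sum_{\gamma\in G(F)}\int_\VV\Phi_1\cdot\omega(\gamma)\Phi_2\,dx=-\sum_{t\gg0}\int_{\Omega_t}\Phi_1P_{\Phi_2}\,d\mu_t,\label{eq:two}\\
\dg{\theta^0(\Phi_1)\theta^0(\Phi_2)\theta^0(\Phi_3)}&=\frac12\sum_{t\in\cT}\int_{\Omega_t}P_{\Phi_1}P_{\Phi_2}P_{\Phi_3}\,d\mu_t.\label{eq:three}
\end{align}
\end{prop}
\begin{proof}
The sum in Theorem~\ref{thm:SW} runs over the Lagrangian subspaces of a sum $E_1\oplus\dots\oplus E_r$ of symplectic planes.
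If a Lagrangian is a direct sum along a partition of $\{1,\dots,r\}$, then its term is the product of the terms of its summands.
Multiplication by $\kappa$ does not change $\dg{\,\cdot\,}$.
Expanding $\theta^0=\theta-\dg\theta\kappa$, we find for $r=2,3$ that $(-1)^r\dg{\prod_i\theta^0(\Phi_i)}$ is the sum over the \emph{indecomposable} Lagrangians.

These form a single orbit of $G(F)^r$.
For $r=2$ they are the graphs of anti-symplectic maps, and $\{1\}\times G(F)$ permutes them simply transitively.
For $r=3$, see \cite{Gar,PSR} or argue as follows.
An indecomposable Lagrangian meets each $E_i\oplus E_j$ in a line.
The two such lines involving $E_i$ are orthogonal, so they project onto the same line of $E_i$.
In suitable symplectic coordinates $(p_i,q_i)$ the Lagrangian is therefore $\{p_1=p_2=p_3,\ q_1+q_2+q_3=0\}$.

The orbit is represented by the product of $w$, placed in the first factor, and a Levi element in $\SL_r(F)$ with first row $(1,\dots,1)$.
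Since $\prod_v\epsilon_v=-1$, its term is $-\int_\VV\prod_i\Phi_i(x)\,dx$.
This proves the first equality in~\eqref{eq:two}, and the second one follows from~\eqref{eq:poisson}.

For $r=3$ the stabilizer consists of the triples $(n(b_i)m(a))_i$ with $b_1+b_2+b_3=0$.
We sum first over $b=b_1+b_2+b_3$ and use~\eqref{eq:poisson}.
The left-hand side of~\eqref{eq:three} becomes
\[
\sum_{(\gamma_i)\in T(F)\backslash(N(F)\backslash G(F))^3}\ \sum_{t\gg0}\int_{\Omega_t}\prod_{i=1}^3\omega(\gamma_i)\Phi_i\,d\mu_t .
\]
Each $t\gg0$ equals $a^2t'$ for a unique $t'\in\cT$ and two values of $a\in F^\times$.
The substitution $x\mapsto ax$ preserves the measures and replaces $\gamma_i$ by $m(a)\gamma_i$.
It thus unfolds the quotient by $T(F)$, and gives~\eqref{eq:three}.
Lemma~\ref{lem:conv} justifies these rearrangements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Let $\alpha=\theta^0(\Phi)$.
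By~\eqref{eq:mass}, for every Gaussian $\Phi_1$ we have
\[
\dg{\theta^0(\Phi_1)\alpha}=\dg{\theta(\Phi_1)\alpha}=\sum_{t\gg0}\int_{\Omega_t}\Phi_1u_\alpha\,d\mu_t,
\]
where $u_\alpha$ is extended by invariance under $F^\times$.
On each $\Omega_t$ the function $P_\Phi$ is $K$-invariant and independent of $x_\infty$.
Comparing with~\eqref{eq:two} and varying $\Phi_1$, we get $u_\alpha=-P_\Phi$.
Now \eqref{eq:three}, \eqref{eq:mass} and Lemma~\ref{lem:conv} give the theorem for the classes $\theta^0(\Phi_i)$.
These span all primitive classes by Theorem~\ref{thm:BMM}.
\end{proof}

\section{The large sieve for special divisors}

In this section we prove Theorem~\ref{thm:sieve}.
We fix a finitely supported $c\ge0$ on $\cS$, and assume that $k$ exceeds a suitable absolute constant.
The indices $t,t'$ run over the finitely many elements of $\cT$ for which $c$ is non-zero on $\Omega_t$.
A subscript $0$ denotes the component at $v_0$, and a superscript $\flat$ the product of all other components.

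\subsection{A Kuznetsov formula}\label{sec:kuz}
On $G_0=\SL_2(\RR)$ we use the coordinates $g=n(a)m(\sqrt y)r_\phi$, where $r_\phi$ is the rotation with bottom row $(-\sin\phi,\cos\phi)$, and the measure $y^{-2}da\,dy\,d\phi$.
We write $h^*(g)=\overline{h(g^{-1})}$.
Let
\[
W(g)=\mathrm{const}\cdot e(a)\,y^{k/2}e^{-2\pi y}e^{ik\phi},\qquad\int|W|^2\,y^{-2}dy\,d\phi=1 .
\]
The sphere $\{Q=t_0\}$ in $\VV_{v_0}$ has measure $s_kt_0^{k-1}$, where $s_k=(2\pi)^k/(k-1)!$.

Choose even $K$-invariant functions $\varphi_t\in S(V(\Ad_f))$ that equal $c/2$ on the vectors of norm $t$, and put
\[
\Phi_t=(s_kt_0^{k-1})^{1/2}\,\varphi_t\otimes\bigotimes_{v\mid\infty,\ v\ne v_0}e^{-2\pi(Q-t_v)}\in S(\VV^\flat).
\]
\begin{defi}
Let $f$ be a continuous function on $G_0$ with $f(g)=O(\|g\|^{-4})$.
We set
\begin{gather*}
f_{t,t'}(g)=(\omega(g^\flat)\Phi_t,\Phi_{t'})_{L^2}\cdot(t_0t_0')^{1/2}f\big(m(t_0'^{\,1/2})\,g_0\,m(t_0^{-1/2})\big),\qquad g\in G(\Ad),\\
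\cK(f)=\sum_{t,t'}\iint_{(F\backslash\Ad)^2}\ \sum_{\gamma\in G(F)}f_{t,t'}\big(n(-a')\gamma n(a)\big)\psi(t'a'-ta)\,da\,da'.
\end{gather*}
\end{defi}
By~\eqref{eq:decay} the sum converges absolutely and uniformly.
To unfold it, we define
\begin{align*}
I(f)&=\frac12\int_\RR\big(f(n(a))+(-1)^kf(-n(a))\big)e(-a)\,da,\\
J_f(\beta)&=\iint_{\RR^2}f\big(n(-a')m(\beta)wn(a)\big)e(a'-a)\,da\,da',\qquad\beta\in\RR^\times,\\
\Kl_{t,t'}(b)&=\iint_{\Omega_t\times\Omega_{t'}}c(x)c(y)\,\psi^\flat\big(b(x,y)\big)\,d\mu_t\,d\mu_{t'},\qquad b\in F.
\end{align*}
In sums over $t,t',b$ we abbreviate $\beta=b_0(t_0t_0')^{1/2}$.

\begin{lemma}\label{lem:kuz}
We have $\Kl_{t,t'}(b)=O\big(\prod_{v\ne v_0}\max(1,|b|_v)^{6-k}\big)$, and
\begin{equation}\label{eq:kuz}
\cK(f)=\|c\|_2^2\,I(f)-\frac14\sum_{t,t'}\sum_{b\in F^\times}\Kl_{t,t'}(b)\frac{J_f(\beta)}{s_k(i\beta)^k}.
\end{equation}
\end{lemma}
\begin{proof}
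We use the Bruhat decomposition.
The coset $m(b)N(F)$ contributes only if $t=b^2t'$, that is, if $t=t'$ and $b=\pm1$.
By Fourier inversion these cosets give $\sum_t\frac14\int_{\Omega_t}c^2d\mu_t\cdot2I(f)$, which is the first term by~\eqref{eq:mass}.

The double coset of $m(b)w$ unfolds to an integral over $\Ad^2$.
Its factor at $v_0$ is $(t_0t_0')^{-1/2}J_f(\beta)$.
We have $\prod_{v\ne v_0}\epsilon_v\chi_v(b)|b|_v^k=-(ib_0)^{-k}$.
Hence, again by Fourier inversion, the remaining factor is
\[
\iint\big(\omega(n(-a')m(b)wn(a))\Phi_t,\Phi_{t'}\big)_{L^2}\,\psi^\flat(t'a'-ta)\,da\,da'
=-\frac{\Kl_{t,t'}(b)}{4s_k(ib_0)^k(t_0t_0')^{(k-1)/2}} .
\]
This proves~\eqref{eq:kuz}.
Moreover,
\begin{equation}\label{eq:cell}
n(-a')m(b)wn(a)=\frac1b\begin{pmatrix}a'&b^2+aa'\\-1&-a\end{pmatrix}.
\end{equation}
The norm of this matrix at $v$ is at least $|b|_v^{-1}\max(1,|a|_v,|a'|_v,|b|_v)$, up to a constant at the real places.
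The bound on $\Kl_{t,t'}(b)$ now follows from~\eqref{eq:decay} and the integrability of $\prod_v\max(1,|a|_v)^{-3}$.
\end{proof}

\begin{prop}\label{prop:bessel}
For every $h\in C_c(G_0)$ we have
\[
\cK(h*h^*)\ge\Big|\int_{G_0}\overline h\,W\,dg\Big|^2\,\|Z(c)^0\|^2 .
\]
\end{prop}
\begin{proof}
We first show that $\cK(h*h^*)\ge0$ for every $h\in L^1(G_0)$ for which $\cK(h*h^*)$ is defined.
The key point is Li's positivity in the stable range~\cite{Li}, whose proof we recall.
Let $S$ be a finite set of finite places, $\sigma$ a unitary representation of $G(F_S)$, and $\Xi\in S(V(F_S))\otimes\sigma$.
Each $V_v$ contains two hyperbolic planes.
After a partial Fourier transform, $\Xi$ is thus a compactly supported function on $\mathrm{Mat}_2(F_S)$ with values in a unitary representation $\sigma'$, and $g$ acts by $\Xi(x)\mapsto\sigma'(g)\Xi(xg)$.
Singular matrices have measure zero, so
\begin{equation}\label{eq:Li}
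\int_{G(F_S)}\big((\omega\otimes\sigma)(g)\Xi,\Xi\big)\,dg=\int_{\GL_2(F_S)/G(F_S)}\Big\|\int_{G(F_S)}\sigma'(g)\Xi(xg)\,dg\Big\|^2dx\ge0 .
\end{equation}

For a radial $\xi\in S(\VV_{v_0})$ put $f_\xi(g)=(\omega(g)\xi,\xi)_{L^2}$.
Let $\xi_k$ be the unit vector proportional to $e^{-2\pi Q}$.
It generates the discrete series of weight $k$.
If $d_k$ is its formal degree, then $p=d_kf_{\xi_k}$ is integrable and $p=p^*=p*p$.
Hence, for $f=h*h^*$, the archimedean factor of $f_{t,t'}$ has the form $h_{t'}*h_t^*$ with $h_t\in L^1(G(F_\infty))$.

Let $\sigma$ be the right regular representation on $L^2(G(F)\backslash G(\Ad))$, and let $e_t$ be arbitrary vectors in it.
Apply~\eqref{eq:Li} to $\Xi=\sum_t\varphi_{t,S}\otimes\sigma(h_t^*)e_t^S$, where $e_t^S$ is the average of $e_t$ over $\prod_{v\notin S,\,v\nmid\infty}G(\mathcal O_v)$, and let $S$ grow.
Dominated convergence gives
\[
\sum_{t,t'}\int_{G(\Ad)}f_{t,t'}(g)\,(\sigma(g)e_t,e_{t'})\,dg\ge0 .
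\]
So the continuous matrix kernel $\sum_\gamma f_{t,t'}(g'^{-1}\gamma g)$ is positive semi-definite, and $\cK(h*h^*)\ge0$.

Next we claim that, with $\xi(1)$ denoting the value of $\xi$ on $\{Q=1\}$,
\begin{equation}\label{eq:discrete}
\cK(f_\xi)=s_k|\xi(1)|^2\,\|Z(c)^0\|^2 .
\end{equation}
By Fourier inversion, $I(f_\xi)$ and $J_{f_\xi}$ equal $|\xi(1)|^2$ times quantities independent of $\xi$.
By~\eqref{eq:kuz} we may then assume that $\xi=\xi_k$.
The functions $\Psi_t=\Phi_t\otimes t_0^{1/2}\omega(m(t_0^{-1/2}))\xi_k$ are Gaussian.
By~\eqref{eq:two}, the sum over $\gamma$ in the definition of $\cK(f_{\xi_k})$ equals
\[
\big(\theta^0(\omega(n(a))\Psi_t),\ \theta^0(\omega(n(a'))\Psi_{t'})\big)_H .
\]
The integration over $a$ extracts from $\theta^0(\Psi_t)$ the terms with $Q(x)=t$.
Their sum over $t$ is $s_k^{1/2}\xi_k(1)Z(c)^0$, which proves~\eqref{eq:discrete}.

Finally let $h\in C_c(G_0)$ and $h_1=h-h*p$.
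Then $h*h^*=h_1*h_1^*+f_\xi$, with $\xi=d_k^{1/2}\omega(\overline h)\xi_k$.
By Schur orthogonality and Plancherel's formula on $N(\RR)$, the function $(s_kd_k)^{1/2}(\omega(g)\xi_k)(1)$ has norm one on $N(\RR)\backslash G_0$, so it equals $W(g)$ up to a phase.
Therefore $s_k|\xi(1)|^2=|\int\overline hW|^2$, and we conclude by~\eqref{eq:discrete} and $\cK(h_1*h_1^*)\ge0$.
\end{proof}

\subsection{The Kloosterman terms}
From now on, $C$ and $\delta$ denote positive \emph{absolute} constants, which may change from line to line.

Let $q$ be a continuous integrable function on $\RR$ whose transform $\widehat q(\beta)=\int q(s)e(2\beta s)\,ds$ is $O(\beta^{-2})$.
By Lemma~\ref{lem:kuz}, the series
\[
\nu(q)=\frac14\sum_{t,t'}\sum_{b\in F}\Kl_{t,t'}(b)\,\widehat q(\beta)
\]
converges absolutely.
Suppose that $q\ge0$.
Since $c\ge0$, the summand is then a positive-definite function of $b$.
A summable positive-definite function on a discrete abelian group has non-negative sum, so $\nu(q)\ge0$.
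We put
\[
q_0(s)=\frac1{\pi(1+s^2)},\qquad\widehat{q_0}(\beta)=e^{-4\pi|\beta|},\qquad M=\nu(q_0)<\infty .
\]
By positivity, $|q|\le Aq_0$ implies $|\nu(q)|\le AM$.

\begin{lemma}\label{lem:small}
Let $B,R\ge1$, and let $f\in C_c^2(G_0)$ have its left-invariant derivatives of order at most two bounded by $B$.
Suppose that on the support of $f$ we have $\|g\|\le B$, and the lower left entry has absolute value at most $14/(kR)$.
Then
\[
\big|\cK(f)-\|c\|_2^2\,I(f)\big|\le(BkR)^C\Big(\frac5{6R}\Big)^kM .
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:cell}, $J_f(\beta)$ vanishes for $|\beta|<kR/14$, and
\[
J_f(\beta)=\beta^2\iint f\begin{pmatrix}x&\beta(1-xy)\\-1/\beta&y\end{pmatrix}e(\beta(x+y))\,dx\,dy .
\]
So $J_f$ and its first two derivatives are bounded by $CB^C\beta^2$.
Let $A(\beta)=J_f(\beta)/(s_k(i\beta)^k)$.
Stirling's formula and the inequality $14/(2\pi e)<5/6$ give
\[
\|A\|_{L^1}+\|A''\|_{L^1}\le(BkR)^C\big(5/(6R)\big)^k.
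\]
Hence $A=\widehat q$ with $|q|\le(BkR)^C(5/(6R))^kq_0$.
As $A(0)=0$, the sum subtracted in~\eqref{eq:kuz} is $\nu(q)$, and the lemma follows.
\end{proof}

We now bound $M$ in terms of itself.

\begin{lemma}\label{lem:M}
We have $M\le2\|c\|_1^2+\|c\|_2^2$.
\end{lemma}
\begin{proof}
Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$.
Define $f$ to be zero on the upper triangular matrices, and put
\[
f\big(n(-a')m(\beta)wn(a)\big)=\eta(a)\eta(a')\,e(a-a')\,s_k(i\beta)^ke^{-4\pi|\beta|}.
\]
By~\eqref{eq:cell}, the set $\{|a|,|a'|\le1\}$ is closed in $G_0$, and on it $\|g\|\le2\max(|\beta|,|\beta|^{-1})$.
Thus $f$ is smooth and $O(\|g\|^{-k})$.
We have $I(f)=0$ and $J_f(\beta)=s_k(i\beta)^k\widehat{q_0}(\beta)$.
The terms with $b=0$ in $\nu(q_0)$ add up to $\|c\|_1^2$, hence
\begin{equation}\label{eq:M}
M=\|c\|_1^2-\cK(f).
\end{equation}
In the coordinates $(a',\beta,a)$, invariant vector fields have coefficients polynomial in $a,a',\beta^{\pm1}$, and the Haar measure is a multiple of $|\beta|^{-3}da'\,d\beta\,da$.
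For bounded $j$ we have $s_k\int_0^\infty\beta^{k+j}e^{-4\pi\beta}d\beta\le k^C2^{-k}$.
So every derivative of $f$ of bounded order, taken on the left and on the right, has $L^1$-norm at most $k^C2^{-k}$, and is $O(\|g\|^{-4})$.

We regard the enveloping algebra as the algebra of distributions supported at $1$.
Let $D_1$ be the cube of an elliptic element of order two, and let $D_2$ be the Dirac mass at $1$.
A local fundamental solution of $D_1$ is of class $C^2$ and smooth away from $1$, and its derivatives grow at most polynomially near $1$.
Cutting it off at distance $\delta/k$, we get
\[
D_2=h_1*D_1+h_2*D_2,
\]
where the $h_i$ have $C^2$-norm at most $k^C$ and are supported within distance $\delta/k$ of $1$.
Lemma~\ref{lem:small} with $R=1$ gives $\cK(h_i*h_i^*)\le k^C(\|c\|_2^2+M)$.

Let $[g]$ denote the Dirac mass at $g$.
By Proposition~\ref{prop:bessel} and the Cauchy--Schwarz inequality,
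\[
|\cK(h_i*[g]*h_j^*)|^2\le\cK(h_i*h_i^*)\,\cK(h_j*h_j^*)\qquad\text{for all }g\in G_0 .
\]
We write $f=\sum_{i,j}h_i*(D_i*f*D_j^*)*h_j^*$ and integrate over $g$.
With~\eqref{eq:M}, this yields
\[
M\le\|c\|_1^2+k^C2^{-k}\big(\|c\|_2^2+M\big).
\]
Since $M$ is finite and $k^C2^{-k}\le1/2$ for large $k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Fix a smooth $\zeta\colon\RR\to[0,1]$ supported in $[0.9,2]$ and equal to $1$ on $[0.95,1.5]$.
For a smooth $\pi$-periodic $\rho\colon\RR\to[0,1]$ with mean value $\bar\rho$, and $\eta$ as above, let
\[
h(g)=\eta(a)\,\zeta(4\pi y/k)\,\rho(\phi)\,W(g).
\]
Under the probability measure $|W|^2y^{-2}dy\,d\phi$, the angle $\phi$ is uniform and $4\pi y$ has the Gamma distribution of shape $k-1$.
Therefore
\[
\int_{G_0}\overline h\,W\,dg\ge(1-e^{-\delta k})\bar\rho,\qquad I(h*h^*)=\int|\zeta\rho W|^2\,y^{-2}dy\,d\phi\le1 .
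\]
The lower left entry of $gg'^{-1}$ has absolute value $|\sin(\phi-\phi')|/\sqrt{yy'}$.
For $g,g'$ in the support of $h$ this is at most $14|\sin(\phi-\phi')|/k$, because $4\pi/0.9<14$.

Take first $\rho=1$.
Then Lemma~\ref{lem:small} applies to $h*h^*$ with $R=1$ and $B=k^C$.
Proposition~\ref{prop:bessel} gives
\[
(1-e^{-\delta k})^2\|Z(c)^0\|^2\le\|c\|_2^2+k^C(5/6)^kM,
\]
and~\eqref{eq:LS1} follows from Lemma~\ref{lem:M}.

Now take $\rho(\phi)=\rho_0(4R\sin\phi)$, where $\rho_0$ is a fixed even cutoff, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.
Then $\bar\rho\ge\delta/R$, and $|\sin(\phi-\phi')|\le1/R$ on the support.
So Lemma~\ref{lem:small} applies with this $R$ and $B=(kR)^C$, and the same argument gives~\eqref{eq:LS2}.
\end{proof}

\section{The positivity of nef classes}\label{sec:nef}

In this section we prove Theorem~\ref{thm:nef}.
We first bound the negative part of $u_\alpha$, by a level set argument of the kind used with Tomas--Stein restriction estimates~\cite{Tom}.

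\begin{lemma}\label{lem:neg}
Let $\alpha$ be a real primitive class with $\|\alpha\|\le1$ and $u_\alpha\ge-1$, and put $u_-=\max(-u_\alpha,0)$.
If $n$ is large, then
\[
\sum_{Z\in\cS}\dg Z\,u_-(Z)^3\le\|\alpha\|^2+e^{-\delta n}.
\]
\end{lemma}
\begin{proof}
If $c\ge0$ is finitely supported in $\{u_\alpha<0\}$, then
\begin{equation}\label{eq:dual}
\sum_Z\dg Z\,c(Z)u_-(Z)=(Z(c)^0,\alpha)_H\le\|\alpha\|\,\|Z(c)^0\| .
\end{equation}
Let $\varepsilon$ be the quantity $e^{-\delta n}$ in~\eqref{eq:LS1}, and put $\lambda_0=\varepsilon^{1/4}$.

We begin with the small values of $u_-$.
Let $0<\lambda\le1$, let $c$ be the indicator function of a finite subset of $\{u_-\ge\lambda\}$, and let $v=\|c\|_1=\|c\|_2^2$.
If $v\ge1$, then \eqref{eq:dual} and~\eqref{eq:LS2} with $R=v^{2/n}$ give
\[
\lambda^2v^2\le2n^Cv^{1+2C/n}\le2n^Cv^{6/5}.
\]
Hence $\sum_{u_-(Z)\ge\lambda}\dg Z\le n^C\lambda^{-5/2}$ in all cases, and
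\[
\sum_{u_-(Z)\le\lambda_0}\dg Z\,u_-(Z)^3\le\int_0^{\lambda_0}3\lambda^2\cdot n^C\lambda^{-5/2}\,d\lambda=6n^C\varepsilon^{1/8}.
\]

For the large values, take a finite subset $\mathcal A$ of $\{u_->\lambda_0\}$, and put $c=u_-^2\mathbf 1_{\mathcal A}$ and $Y=\sum_{Z\in\mathcal A}\dg Zu_-(Z)^3$.
Since $u_-\le1$, we have $\|c\|_2^2\le Y$.
Also $\|c\|_1\le Y/\lambda_0$.
By~\eqref{eq:dual} and~\eqref{eq:LS1},
\[
Y^2\le\|\alpha\|^2\big((1+\varepsilon)Y+\varepsilon^{1/2}Y^2\big).
\]
Thus $Y\le\|\alpha\|^2(1+\varepsilon)/(1-\varepsilon^{1/2})$, independently of $\mathcal A$.
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
Let $L$ be nef, so that $\dg L$, $\dg{L^2}$, $\dg{L^3}$ and all $\dg{LZ}$ are non-negative.
If $\dg L=0$, then $L=0$ by the Hodge index theorem.
Otherwise we scale $L$ to $\kappa+\alpha$ with $\alpha$ primitive.
Then $\dg{L^2}=1-\|\alpha\|^2\ge0$ and $u_\alpha\ge-1$.
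Theorem~\ref{thm:cubic} and Lemma~\ref{lem:neg} give $\dg{\alpha^3}\le\|\alpha\|^2+e^{-\delta n}$.
Therefore
\[
0\le\dg{L^3}=1-3\|\alpha\|^2+\dg{\alpha^3}\le1-2\|\alpha\|^2+e^{-\delta n},
\]
and $\|\alpha\|^2\le\frac12+e^{-\delta n}$.
For two such classes $L_i=\kappa+\alpha_i$ we conclude that
\[
\dg{L_1L_2}=1-(\alpha_1,\alpha_2)_H\ge\tfrac12-e^{-\delta n}.\qedhere
\]
\end{proof}

\section{The case of arbitrary lattices}

In this section we deduce Theorem~\ref{thm:main}.
Let $\Gamma\subset\mathrm{Aut}(\cD)$ be a lattice, with $n\ge7$.
By Margulis' arithmeticity theorem~\cite{Mar}, it is commensurable with the image of an arithmetic subgroup of a simply connected group $\mathbf H$ over a totally real field $F$, possibly $\QQ$.
The group $\mathbf H$ is $\Spin(n,2)$ at one real place $v_0$ and compact at the others.
By the classification of classical groups, it is the spin group either of a quadratic space, or of a skew-Hermitian space over a quaternion division algebra that splits at all real places.

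We will use the congruence subgroup property in the following form, due to Kneser~\cite{Kne}; see also~\cite{PR}.
If $V$ is a quadratic space of dimension at least $8$ over a totally real field, with Witt index at least two at some real place, then every arithmetic subgroup of $\Spin(V)$ is a congruence subgroup.

\begin{lemma}\label{lem:restrict}
Let $\cD'\subset\cD$ be a complex submanifold of positive dimension, and let $f$ be a non-constant holomorphic map on $\cD$.
Then $f\circ g$ is non-constant on $\cD'$ for some $g\in\mathbf H(F)$.
\end{lemma}
\begin{proof}
The group $\Spin(n,2)$ acts transitively on $\cD$ with irreducible isotropy representation.
Hence the $g\in\Spin(n,2)$ for which $df$ is non-zero on $g\cD'$ form a non-empty open set.
It meets the dense subgroup $\mathbf H(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $f$ is a non-constant $\Gamma$-invariant holomorphic map from $\cD$ to a Riemann surface.

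We first reduce to the case of a quadratic space.
Suppose that $\mathbf H$ arises from a skew-Hermitian form $h$ on a right module $E$ over a quaternion algebra $\mathbb B$.
Choose anticommuting pure quaternions $\mathbf i,\mathbf j\ne0$ with $\mathbf j^2\gg0$, so that $F'=F(\mathbf j)$ is a totally real field.
Write $h=h_1+\mathbf ih_2$ with $F'$-valued $h_1,h_2$.
On the $F'$-space $E$, of even dimension $n+2$, the form $h_1$ is skew-Hermitian for $F'/F$, and $h_2$ is symmetric and bilinear.
All real places split in $F'$, so $h_1$ has Witt index at least $n/2$ by the Hasse--Minkowski theorem.
The variety of $h_1$-isotropic subspaces of dimension $n/2$ is thus a flag variety with a rational point, and it satisfies weak approximation.

At a real place $v$, the space $E_v$ is a sum of two copies of the real quadratic space that defines $\mathbf H(F_v)$.
The form $h_2$ is a multiple of the given form on each copy, and $h_1$ is a multiple of the induced pairing between the copies.
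An isotropic subspace is therefore a pair $U_1\perp U_2$ of subspaces of that quadratic space.
Choose a rational isotropic subspace $V\subset E$ such that at $v_0$ the space $U_1$ has signature $(n/2-2,2)$.
Then $(V,h_2)$ is non-degenerate, and it is definite at all real places of $F'$ but one.
The embedding $V\otimes_{F'}\mathbb B\subset E$ gives a homomorphism $\Res_{F'/F}\Spin(V)\to\mathbf H$, which induces the standard embedding of the domain of $U_1$.
By Lemma~\ref{lem:restrict}, we may replace $\mathbf H$ by $\Spin(V)$, the field $F$ by $F'$, and $n$ by $n/2-2$.

Now let $\mathbf H=\Spin(V)$.
After scaling, $V$ has signature $(n,2)$ at $v_0$ and is positive definite at the other real places.
By Kneser's theorem, $f$ is invariant under $\mathbf H(F)\cap\prod_vK_v$ for some compact open subgroup $\prod_vK_v$ of $\mathbf H(\Ad_f)$.
Let $S$ be the finite set of places where $K_v$ does not contain the kernel $\mu_2$ of $\Spin(V)\to\SO(V)$.
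Choose a totally real quadratic extension $F'/F$ in which all places of $S$ are inert.
Let $s$ be the largest even integer with $2s\le n-1$.
Let $V'$ be a quadratic space of dimension $s$ over $F'$, of signature $(s-2,2)$ at one place above $v_0$ and positive definite at the other real places.
Its trace form has codimension at least three in $V$, so it embeds in $V$ by the Hasse--Minkowski theorem.
We obtain a homomorphism $\iota\colon\Res_{F'/F}\Spin(V')\to\mathbf H$ and an embedding $\cD'\subset\cD$ of the domain of $V'$.

Take $g$ as in Lemma~\ref{lem:restrict}, and put $K'=\iota^{-1}\big(g^{-1}(\prod_vK_v)g\big)$.
On the central subgroup $\Res_{F'/F}\mu_2$ the map $\iota$ is the norm, which is trivial on $\mu_2(F'_v)=\{\pm1\}$ for inert $v$.
Hence $K'$ contains all finite adelic points of this subgroup, and $\Gamma_{K'}$ is a congruence subgroup of $\SO(V')$ by Lemma~\ref{lem:spin}.
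So $f\circ g$ induces a non-constant map on a Shimura variety $X$ as in Section~\ref{sec:setup}, of even dimension $s-2$.
Since $F'\ne\QQ$, the variety $X$ is compact, and the target of the map is a compact curve.
The class $L$ of a fiber is nef, with $\dg L>0$ and $L^2=0$.
If the original dimension is large enough, then $s-2\ge n_1$, and this contradicts Theorem~\ref{thm:nef}.
\end{proof}

\end{document}
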